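\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\mfc}{\mathfrak c}
\newcommand{\mfd}{\mathfrak d}
\newcommand{\mfe}{\mathfrak e}
\newcommand{\mfr}{\mathfrak r}
\newcommand{\bg}{\mathbf g}
\newcommand{\OO}{\mathcal O}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hd}{h_{\mathrm{del}}}
\DeclareMathOperator{\Tr}{Tr}
\let\Re\relax
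\DeclareMathOperator{\Re}{Re}

\title{Universality to All Orders for the Characteristic Polynomial\\ of I.I.D. Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:} We prove that the microscopic correlations of the log-characteristic polynomial of a real or complex i.i.d.\ matrix are universal to all orders in the dimension. In the bulk they agree, up to an error $n^{-D}$ with $D$ arbitrary, with those of the Ginibre ensemble reweighted by a single invariant polynomial that is bounded in every $L^p$. We assume neither moment matching nor smoothness, so sign matrices are included. Under Cram\'er's condition the same holds for the eigenvalue correlation functions. For complex entries we deduce bulk universality with the essentially optimal rate $n^{-1+\eps}$ for every entry distribution. Under Cram\'er's condition we also obtain a complete asymptotic expansion, whose first correction is proportional to the fourth cumulant. The proof does not use Dyson Brownian motion.}

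\tableofcontents

\section{Introduction}

Let $X$ be an $n\times n$ matrix with i.i.d.\ centered entries of variance $1/n$. Its spectrum is encoded in the field
\[
P_X(z)=\log|\det(X-z)|,
\]
whose Laplacian is $2\pi$ times the eigenvalue counting measure. Cipolloni and Landon \cite{CL25} showed that the maximum of the centered field over the bulk is $(1+o(1))\log n/\sqrt2$ for every real or complex entry distribution. Behind this result, and behind later work on the same field, is a more basic question. How accurately is the fine structure of $P_X$ determined by that of a Gaussian matrix?

The available methods combine a Gaussian perturbation with a four moment comparison. On microscopic scales they give errors $n^{-c}$ with a small exponent $c$. Some error is unavoidable, because the fourth cumulant $\kappa_4$ of the entries is already visible in the macroscopic fluctuations \cite{CES23}.

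We show that the whole dependence on the entry distribution can be absorbed in a reweighting of the Gaussian ensemble. Let $G$ be a Ginibre matrix of the same symmetry class as $X$. For every $D$ there is a conjugation invariant polynomial $g_n$, with $\|g_n(G)\|_{L^p}=\OO(1)$ for all $p$, such that
\begin{equation}\label{eq:intro}
\E\,\Phi(X)=\E\big[g_n(G)\,\Phi(G)\big]+\OO(n^{-D}).
\end{equation}
Here $\Phi$ is any correlation observable of $P_X$ of bounded order in the bulk, resolved well below the eigenvalue spacing. The points involved may merge, and they may approach the real axis. The function $g_n$ is the same for all of them.

Formula \eqref{eq:intro} is an Edgeworth expansion of arbitrary order for local spectral statistics. It holds for lattice distributions, for which the scalar Edgeworth expansion fails. Its right side is a Gaussian integral, and we evaluate it in the complex case. The local $k$-point functions at $z$ then turn out to be those of the Ginibre point process with the modified density
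\begin{equation}\label{eq:intro2}
\frac1\pi\Big(1-\frac{\kappa_4(2|z|^2-1)}{n}\Big),
\end{equation}
up to $\OO(n^{-3/2})$, and they have a complete expansion in powers of $n^{-1/2}$. For the unregularized eigenvalue statistics these last two statements require Cram\'er's condition.

\subsection{Universality and its corrections in random matrices}

Tao and Vu \cite{TV15} proved local universality for i.i.d.\ matrices with four Gaussian moments. In the bulk this hypothesis was removed by Maltsev and Osman \cite{MO} for complex entries, and by Dubova and Yang \cite{DY} and Osman \cite{Os} for real entries. None of these works gives an error better than a small unspecified power of $n$.

After \cite{CL25}, Cipolloni and Landon \cite{CL26} computed joint fractional moments of $|\det(X-z_i)|$ at mesoscopically separated points, with relative error $n^{-c}$, and proved convergence to subcritical Gaussian multiplicative chaos. The critical chaos is studied in \cite{CFG}. Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK} proved hyperuniformity with an explicit but non-optimal exponent. Their work shows how delicate it is to quantify errors on the microscopic scale with the existing tools.

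For Hermitian matrices, Tao and Vu \cite{TV11} conjectured that the fourth moment produces a correction of relative order $1/n$ to the eigenvalue locations. Edelman, Guionnet and P\'ech\'e \cite{EGP} computed corrections of this kind for complex ensembles with a Gaussian component. Formula \eqref{eq:intro2} is the non-Hermitian counterpart, without a Gaussian component. We know of no earlier expansion to all orders for bulk statistics of non-invariant non-Hermitian matrices.

\subsection{Methods}

We replace the entry distribution by a signed measure $\mu_1$ that has a polynomial density with respect to the Gaussian and matches many moments. It is joined to the Gaussian by the Ornstein--Uhlenbeck family $\mu_\zeta$. We then study the expectation of an observable as an analytic function of $\zeta$.

\subsubsection{Low degrees}

The $d$-th Taylor coefficient at $\zeta=0$ pairs the $d$-th Hermite component of the observable with that of the likelihood ratio. The latter has norm as large as $n^{d/3}$ for fixed $d$. Spectral observables, however, are conjugation invariant. After averaging over conjugations, one large direction survives, namely that of $\Tr XX^*$. A random dilation of size $n^{-1+\eps}$ suppresses it, and the coefficients then decay geometrically for all $d\le n^{0.9}$. This step produces $g_n$.

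The computation is in the spirit of the low-degree likelihood ratio method \cite{KWB}, and especially of its invariant form in \cite{KMW}.

\subsubsection{High degrees}

To discard the remaining coefficients, we bound the expectation by $\exp(n^{0.88})$ on a fixed complex neighborhood of $[0,1]$. The trivial bound is $\exp(Cn^2)$. The Schwarz lemma then shows that the Taylor polynomial of degree $n^{0.9}$ is accurate at $\zeta=1$. This use of analyticity is reminiscent of Barvinok's interpolation method \cite{Bar}.

For the bound, we write a trace of a resolvent as a ratio of determinants and represent the denominator by a Gaussian integral, as in the supersymmetry method \cite{Ef}. The observable becomes a polynomial that is of bounded degree in each row, times a function of a few projections of each row. The same structure gives the comparison between $\mu_1$ and the true distribution, one row at a time. It does not need $\mu_1$ to be positive, which is why sign matrices can be treated.

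The complete expansion in the complex case is extracted with the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTH}.

\subsection*{Notations and conventions}

We write $\D_r=\{|z|<r\}$, $|A|^2=A^*A$ and $\langle A\rangle=n^{-1}\Tr A$. The operator norm is $\|A\|$, and $\|Z\|_p$ is the $L^p$ norm of a random variable. The coordinate projection onto $I\subset[n]$ is $\Pi_I$. The letters $c,C$ denote positive constants independent of $n$, and $f\lesssim g$ means $f\le Cg$. The exponent $\xi>0$ is arbitrarily small. An event has \emph{overwhelming probability} if its complement has probability $\OO(n^{-D})$ for every $D$. Throughout, $n$ is large.

\section{Main results}\label{sec:main}

\begin{definition}\label{def:model}
Let $\F=\R$ and $\beta=1$, or $\F=\C$ and $\beta=2$. An i.i.d.\ matrix $X$ has independent entries distributed as $n^{-1/2}\chi$. The variable $\chi\in\F$ has a fixed law $\mu$ with all moments finite, $\E\chi=0$ and $\E|\chi|^2=1$. If $\beta=2$ we also assume $\E\chi^2=0$. We write $G$ for the matrix with Gaussian $\chi$.

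Put $\varphi(y)=\E e^{\ii\Re(\chi y)}$ for $y\in\F$. We say that \emph{Cram\'er's condition} holds if $\limsup_{|y|\to\infty}|\varphi(y)|<1$.
\end{definition}

Cram\'er's condition holds whenever $\mu$ has a nonzero absolutely continuous component. A function of a matrix is called \emph{invariant} if it is unchanged under conjugation by $O(n)$ for $\beta=1$, or by $U(n)$ for $\beta=2$. As in \cite{CL25}, we use the regularization
\[
P_X(z,\eta)=\tfrac12\log\det\big(|X-z|^2+\eta^2\big),\qquad P_X(z,0)=P_X(z).
\]
The microscopic scales are $n^{-1/2}$ for $z$ and $n^{-1}$ for $\eta$. Given $r$ and $\eps$, a function $F=F_n\in C_c^\infty(\D_r^j)$ is \emph{admissible} if $\|\partial^mF\|_\infty\le C_mn^{(1-\eps)|m|}$ for every multi-index $m$.

\begin{theorem}\label{thm:main}
Let $X$ be a real or complex i.i.d.\ matrix. Fix $r\in(0,1)$, $\eps\in(0,\frac1{10})$ and $k,D\in\mathbb N$. There are real invariant polynomials $g_n$ of degree at most $(\log n)^2$, with
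\[
\E g_n(G)=1,\qquad\limsup_{n\to\infty}\|g_n(G)\|_p<\infty\quad\text{for all }p<\infty,
\]
for which the following holds. Let $j\le k$, let $F$ be admissible, let $\eta_1,\dots,\eta_j\in[n^{-3/2+\eps},1]$, and put
\begin{equation}\label{eq:Phi}
\Phi(X)=\int F(z_1,\dots,z_j)\prod_{i=1}^jP_X(z_i,\eta_i)\,\dif^2z_1\cdots\dif^2z_j .
\end{equation}
Then
\begin{equation}\label{eq:main}
\E\,\Phi(X)=\E\big[g_n(G)\Phi(G)\big]+\OO(n^{-D}).
\end{equation}
Under Cram\'er's condition, \eqref{eq:main} holds for all $\eta_i\in[0,1]$. It then also holds for $\Phi=\sum F(\lambda_{i_1},\dots,\lambda_{i_j})$, where the sum is over distinct eigenvalues of the matrix.
\end{theorem}

Our second result evaluates the right side of \eqref{eq:main} in the complex case. For $f\in C_c^\infty(\C^k)$ define
\[
\Phi_{f,z}=\sum_{i_1,\dots,i_k\text{ distinct}}f\big(\sqrt n(\lambda_{i_1}-z),\dots,\sqrt n(\lambda_{i_k}-z)\big).
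\]
The corresponding expectation for the infinite Ginibre process of density $\tau/\pi$ is
\[
I_f(\tau)=\int f(w)\det\Big[\frac\tau\pi e^{\tau(w_a\bar w_b-|w_a|^2/2-|w_b|^2/2)}\Big]_{a,b=1}^k\dif^{2k}w .
\]

\begin{theorem}\label{thm:exp}
Let $X$ be a complex i.i.d.\ matrix and $\kappa_4=\E|\chi|^4-2$. Fix $r<1$ and $f\in C_c^\infty(\C^k)$. The following hold uniformly in $|z|\le r$.
\begin{itemize}
\item[(i)] For every $\eps>0$ we have $\E\,\Phi_{f,z}=I_f(1)+\OO(n^{-1+\eps})$.
\item[(ii)] Under Cram\'er's condition there are coefficients $c_j=c_j(f,z,\mu)$ such that, for every $J$,
\begin{equation}\label{eq:exp}
\E\,\Phi_{f,z}=\sum_{j=0}^Jc_jn^{-j/2}+\OO(n^{-(J+1)/2}).
\end{equation}
The first three are $c_0=I_f(1)$, $c_1=0$ and $c_2=-\kappa_4(2|z|^2-1)I_f'(1)$.
\end{itemize}
\end{theorem}

\begin{remark}[Optimality]
\emph{By (ii), the rate in (i) is optimal up to the factor $n^\eps$, and $g_n$ cannot be replaced by $1$ in \eqref{eq:main}.}
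\end{remark}

\begin{remark}[Rare events]
\emph{For $\Phi\ge0$ as in Theorem \ref{thm:main}, H\"older's inequality gives $\E\Phi(X)\le C_p\|\Phi(G)\|_p+\OO(n^{-D})$ for every $p>1$. Polynomially small Gaussian bounds therefore transfer to general entries with an arbitrarily small loss in the exponent.}
\end{remark}

\begin{remark}[Scope]
\emph{The number $k$ of points is fixed. We make no claim about statistics of all $n$ eigenvalues at once, such as the law of the maximum of $P_X$. We also do not evaluate the right side of \eqref{eq:main} in the real case.}
\end{remark}

\subsection{Preliminaries}

We use two estimates on singular values. The first is the local law \cite[Theorem 3.1]{CES21}, also recalled in \cite[Section 2.1]{CL25}. For $|z|\le r$, $n^{-1}\le\eta\le C$ and $a\in[n]$, with overwhelming probability,
\begin{equation}\label{eq:ll}
\eta\big[(|X-z|^2+\eta^2)^{-1}\big]_{aa}=m+\OO\Big(\frac{n^\xi}{\sqrt{n\eta}}\Big),\qquad
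\eta\big\langle(|X-z|^2+\eta^2)^{-1}\big\rangle=m+\OO\Big(\frac{n^\xi}{n\eta}\Big).
\end{equation}
Here $m=m(z,\eta)$ is deterministic and of order one. In particular, $X-z$ has $\OO(n\eta+n^\xi)$ singular values below $\eta$.

The second is \cite[Theorem 2.1 and Lemma 2.4]{TV08}. For every $D$ there is $B$ such that, for $|z|\le1$,
\begin{equation}\label{eq:tv}
\PP\big(\sigma_{\min}(X-z)\le n^{-B}\big)\le n^{-D}.
\end{equation}
We also use the standard fact that $\|X\|\le3$ with overwhelming probability.

Finally we recall three moment inequalities, valid for $p\ge2$.
\begin{itemize}
\item Let $Z$ be a function of independent variables, and let $Z^{(\alpha)}$ be its value after the $\alpha$-th variable is resampled. Write $\E'$ for the expectation in the resampled variables. By \cite[Theorem 2]{BBLM},
\begin{equation}\label{eq:bblm}
\|Z-\E Z\|_p\le C\sqrt p\,\Big\|\Big(\sum_\alpha\E'|Z-Z^{(\alpha)}|^2\Big)^{1/2}\Big\|_p .
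\end{equation}
\item Under a logarithmic Sobolev inequality with an absolute constant, by \cite{AS},
\begin{equation}\label{eq:lsi}
\|Z-\E Z\|_p\le C\sqrt p\,\big\||\nabla Z|\big\|_p .
\end{equation}
\item For independent centered sub-exponential variables $Z_\alpha$ of variance at most $s^2$, Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\Big\|\sum_\alpha c_\alpha Z_\alpha\Big\|_p\le Cs\sqrt p\,|c|_2+C'p\,|c|_\infty .
\end{equation}
Here $C$ is absolute and $C'$ depends on the tails.
\end{itemize}

\section{Reduction to resolvents; the signed model}\label{sec:red}

\subsection{Resolvent observables}

Let $x=\sqrt nX$ and let $\gamma$ be the law of $\sqrt nG$. We write $\E_\mu$ and $\E_\gamma$ for the two expectations. We identify $\F$ with $\R^\beta$ in such a way that $\chi$ has identity covariance, and we suppress the resulting factor $\sqrt\beta$ in Fourier transforms. Then $\gamma$ is the standard Gaussian measure on $\R^M$, where $M=\beta n^2$.

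A \emph{resolvent observable} is a function
\begin{equation}\label{eq:h}
h(x)=\prod_{j=1}^k\Tr Q_j^{-1},\qquad Q_j=|x-z_j|^2+\eta_j^2,\qquad|z_j|\le r\sqrt n .
\end{equation}
In these units we allow $\eta_j\in[n^{-1+\eps},n^{C_0}]$ in general, and $\eta_j\in[n^{-C_0},n^{C_0}]$ under Cram\'er's condition. The constant $C_0$ is arbitrary but fixed. Note that $0\le h\le n^C$.

Let $K$ be a large integer, chosen last. Exponents written as $n^C$ do not depend on $K$. Let $\psi$ be a Gaussian times a polynomial on $\R$, with $\int\psi=1$ and $\int s^i\psi(s)\,\dif s=0$ for $1\le i\le K$. Put
\[
\sigma=n^{-1+\eps/2},\qquad\psi_\sigma(s)=\sigma^{-1}\psi(s/\sigma),\qquad h^\sigma(x)=\int h(e^sx)\psi_\sigma(s)\,\dif s .
\]

\begin{proposition}\label{prop:key}
Given $k,D,r,\eps,C_0$, there is $g_n$ with the properties listed in Theorem \ref{thm:main} such that, for $K$ large,
\[
\E_\mu h^\sigma=\E_\gamma[g_nh^\sigma]+\OO(n^{-D})
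\]
for all resolvent observables with at most $k$ factors.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the units of Section \ref{sec:main}. Let $T=n^{C_1}$ with $C_1$ large. Define $\Phi^{\rm reg}$ by replacing each factor in \eqref{eq:Phi} with
\[
n\log T-\int_{\eta_i\vee T^{-1}}^Tu\Tr(|X-z_i|^2+u^2)^{-1}\dif u .
\]
This is a superposition of resolvent observables with polynomially bounded total weight. So Proposition \ref{prop:key}, with a larger $D$, applies to $(\Phi^{\rm reg})^\sigma$.

The replacement changes a factor by at most $T^{-2}\big(\|X-z_i\|_{\HS}^2+n\sigma_{\min}(X-z_i)^{-2}\big)$. We use this bound when $\sigma_{\min}\ge n^{-B}$. Otherwise we use \eqref{eq:tv}, H\"older's inequality and the local integrability of all powers of $\log|z|$. For $C_1$ large this gives
\[
\|\Phi(e^sX)-\Phi^{\rm reg}(e^sX)\|_2\le n^{-D},\qquad|s|\le n^{-1/2}.
\]
For all other $s$ this norm is at most $n^Ce^{C|s|}$, and such $s$ contribute negligibly to the average against $\psi_\sigma$.

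It remains to remove the dilation. We have $P_{e^sX}(z,\eta)=ns+P_X(e^{-s}z,e^{-s}\eta)$, and $|(\eta\partial_\eta)^iP_X|\le C_in$ for $i\ge1$. Change variables in $z$, so that derivatives in $z$ fall on $F$. Near $s=0$, the $i$-th derivative of $s\mapsto\Phi(e^sX)$ is then $\OO(n^{C+(1-\eps)i})$ in $L^2$. Since $\psi$ has $K$ vanishing moments, $\|\Phi^\sigma-\Phi\|_2\lesssim n^{C-\eps K/2}$.

All of these estimates also hold for $G$. As $\|g_n\|_2\lesssim1$, we obtain \eqref{eq:main}. The statement on eigenvalues follows from $\sum_i f(\lambda_i)=\frac1{2\pi}\int\Delta f\,P_X$ and inclusion--exclusion.
\end{proof}

\subsection{The signed model}

\begin{lemma}\label{lem:b}
There are a real polynomial $b=1+\OO(|y|^3)$ on $\R^\beta$ and a simply connected domain $\mathcal U$, with $[0,1]\subset\mathcal U\subset\D_2$, such that the following hold. The function $\tilde\varphi(y)=e^{-|y|^2/2}b(\ii y)$ agrees with $\varphi$ to order $K$ at the origin, and
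\begin{equation}\label{eq:bbound}
|b(\ii\zeta y)|\le e^{0.45|y|^2},\qquad y\in\R^\beta,\ \zeta\in\mathcal U .
\end{equation}
\end{lemma}

\begin{proof}
Let $b_0(\ii y)$ be the Taylor polynomial of degree $K$ of $e^{|y|^2/2}\varphi(y)$. Then $b_0=1+\OO(|y|^3)$. Let $0\le\varpi\le1$ be a radial cutoff that equals one near $0$ and is supported in a small ball.

Polynomials are dense among bounded continuous functions for the norm $\sup|\cdot|e^{-|y|^2/4}$. Choose a radial polynomial $q$ close to $(1-\varpi)|y|^{-2K}$ in this norm, and put $b(\ii y)=b_0(\ii y)(1-|y|^{2K}q(y))$. For an arbitrarily small $\delta$ we get
\[
|b(\ii y)|\le|b_0(\ii y)|\big(\varpi(y)+\delta|y|^{2K}e^{|y|^2/4}\big)\le e^{0.4|y|^2}.
\]
This gives \eqref{eq:bbound} for $\zeta\in[0,1]$, with $0.4$ in place of $0.45$. The bound extends to complex $\zeta$ nearby. For small $y$ use $b=1+\OO(|y|^3)$, for large $y$ use that $b$ is a polynomial, and in between use compactness.
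\end{proof}

Let $\mu_\zeta$ be the complex measure on $\F$ with Fourier transform $e^{-|y|^2/2}b(\ii\zeta y)$. Write $B(y)=\prod_\alpha b(y_\alpha)$, where $\alpha$ runs over the $n^2$ entries. With respect to $\gamma$, the product measure $\mu_\zeta^{\otimes n^2}$ has density
\begin{equation}\label{eq:L}
\E'B\big(\zeta(x+\ii x')\big)=\sum_d\zeta^dL_d(x),\qquad x'\sim\gamma .
\end{equation}
The polynomial $L_d$ lies in the $d$-th Wiener chaos, and $\|L_d\|_2\le n^{3d}$. We write $\E_\zeta$ for integration against $\mu_\zeta^{\otimes n^2}$.

\section{Low degrees}\label{sec:low}

\begin{proposition}\label{prop:low}
For $d\le n^{0.9}$ there is a real invariant polynomial $g_{n,d}$ in the $d$-th chaos with the following properties. We have $g_{n,0}=1$, and $\|g_{n,d}\|_p\le C_p3^{-d}$ for $n\ge n_0(p)$. For every invariant $h$ that is bounded together with its derivatives,
\[
\E_\gamma[L_dh^\sigma]=\E_\gamma[g_{n,d}h^\sigma]+\OO\big(3^{-d}n^{-\eps K/4}\|h\|_\infty\big).
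\]
\end{proposition}

Define homogeneous polynomials $\hat h_d$ by $\E_\gamma h(x+y)=\sum_d\hat h_d(y)$. We regard them as functions on $\C^M$, with the Fock norm $\|H\|^2=\bar H(\partial)H(0)$. Then $\|\hat h_d\|$ is the $L^2$ norm of the $d$-th chaos component of $h$, and
\[
\E_\gamma[L_dh]=B(\partial)\hat h_d(0).
\]
Write $\mfr(y)=y\cdot y$ for the complex bilinear form, and $\Delta=\mfr(\partial)$. Let $Y$ and $Y^\dagger$ be the complex linear extensions to $\C^M$ of the maps $x\mapsto x$ and $x\mapsto x^*$. Thus $\mfr=\beta\Tr YY^\dagger$. We write $\|Y\|$ for the larger of the two operator norms.

\subsection{A random matrix of small variance}

We first represent the functional $B(\partial)$ as an expectation. The entries of the representing matrix can be made as small as we wish in $L^2$.

\begin{lemma}\label{lem:y}
For arbitrarily small $\theta>0$ there is a sub-Gaussian vector $y_0\in\C^\beta$ whose holomorphic moments are $\E y_0^\kappa=\partial^\kappa b(0)$ for all multi-indices $\kappa$. It satisfies
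\[
\E|y_0|^2\lesssim\theta^2,\qquad\E|y_0|^4\lesssim\theta^{-2}.
\]
Moreover, $y_0$ is the image under a $\theta^{-2.1}$-Lipschitz map of a measure that satisfies a logarithmic Sobolev inequality with an absolute constant.
\end{lemma}

\begin{proof}
Let $u$ be a standard Gaussian vector in $\C^\beta$ and let $T$ be large. Put
\[
\theta^6=\PP(|u|>T),\qquad R=C_1T\theta^{-2},\qquad y_0=R(|u|-T)_+\frac u{|u|}.
\]
For fixed $\kappa\ne0$, the mean $\E|y_0^\kappa|$ is of order $C_1^{|\kappa|}\theta^{6-2|\kappa|}$.

Now multiply the law of $u$ by $1+2\Re\sum_{\kappa\ne0}c_\kappa\bar\omega^\kappa$, where $\omega_i=u_i/|u_i|$ and $c_\kappa=\partial^\kappa b(0)/\E|y_0^\kappa|$. The sum is finite and involves only $|\kappa|\ge3$. So for $C_1$ large this density lies in $[\frac12,\frac32]$. Integrating over the phases gives the required moments. The logarithmic Sobolev inequality follows from the Holley--Stroock lemma. The map $u\mapsto y_0$ is $R$-Lipschitz, and $R\le\theta^{-2.1}$ for $T$ large.
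\end{proof}

Let $y\in\C^M$ have independent entries distributed as $y_0$. Then $B(\partial)H(0)=\E H(y)$ for every polynomial $H$.

In the rest of this section $C$ is independent of $\theta$, and $n\ge n_0(\theta)$. The Bai--Yin theorem gives $\E\|Y\|\lesssim\theta\sqrt n$. So \eqref{eq:lsi} and \eqref{eq:bern} imply, for $p\le Cn^{0.9}$,
\begin{equation}\label{eq:ynorm}
\big\|\|Y\|\big\|_p\le C\theta\sqrt n,\qquad\|\mfr(y)\|_p\le C\theta^{-1}n\sqrt p .
\end{equation}
The second quantity is not small. To cancel it, let $\bg\sim\gamma$ be independent of $y$ and set
\[
t=-\mfr(y)/M,\qquad y'=y+\sqrt t\,\bg .
\]
The first bound in \eqref{eq:ynorm} also holds for $y+\sqrt{st}\,\bg$ with $s\in[0,1]$, because $\|t\|_p\le C\theta^{-1}\sqrt p/n$.

\begin{lemma}\label{lem:trace}
Let $w$ be a word of length $\ell\le d\le n^{0.9}$ in $Y$ and $Y^\dagger$, and let $p=2d/\ell$. For $d\ge d_0(\theta)$,
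\begin{equation}\label{eq:trace}
\|\Tr w(y')\|_p\le\big(C\theta^{1/5}\sqrt n\big)^\ell\sqrt d .
\end{equation}
For $d<d_0(\theta)$ the same holds with an extra factor $C_\theta$.
\end{lemma}

\begin{proof}
Write $Z=\Tr w$. We call $w$ \emph{radial} if $Z=\mfr/\beta$. We have
\[
|\nabla Z|\le C\ell\sqrt n\,\|Y\|^{\ell-1},\qquad|\Delta Z|\le C\ell^2n^2\|Y\|^{\ell-2}.
\]
The second bound holds because each contraction of two letters produces at most two traces.

\emph{Fluctuation in $\bg$.} Apply \eqref{eq:lsi} conditionally on $y$. The gradient in $\bg$ carries a factor $|t|^{1/2}$, which is $o(1)$ in $L^{4p}$. So $Z(y')-\E_\bg Z(y')$ satisfies \eqref{eq:trace}. If $w$ is radial we are done, since $\E_\bg\mfr(y')=\mfr(y)+tM=0$. From now on $w$ is not radial.

\emph{Drift in $\bg$.} We have
\[
\E_\bg Z(y')-Z(y)=\frac t2\int_0^1\E_\bg\Delta Z(y+\sqrt{st}\,\bg)\,\dif s .
\]
For $\ell\ge4$ its $L^p$ norm is at most $\theta^{-3}(C\theta\sqrt n)^\ell\sqrt p$. This suffices, because $\ell-3\ge\ell/5$. For $\ell\le2$ we have $\Delta Z=\OO(n)$. For $\ell=3$, $\Delta Z$ is a combination of $\Tr Y$ and $\Tr Y^\dagger$ with coefficients $\OO(n)$. In these cases the drift is $o(n^{\ell/2}\sqrt d)$ in $L^p$.

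\emph{The mean of $Z(y)$.} If $\ell\ge\log_2n$, use $|Z|\le n\|Y\|^\ell$. Otherwise expand $Z$ as a sum over closed walks. Only walks that use each entry at least three times contribute, each with weight at most $C^\ell$. If the entries used form a tree, each is used an even number of times, so the walk has at most $\ell/4+1$ vertices. If not, it has at most $\ell/3$ vertices.

Hence $\E Z$ vanishes for $\ell\le2$. It is $\OO(n)$ for $\ell=3$, it is $\OO(n^2)$ for $\ell=4$, and it is at most $(C\ell)^\ell n^{0.45\ell}$ for $\ell\ge5$. All of these satisfy \eqref{eq:trace}. The case $\ell=4$ is where $d\ge d_0(\theta)$ is needed.

\emph{Fluctuation of $Z(y)$.} For $\ell\ge4$, \eqref{eq:lsi} gives the bound $\theta^{-3.1}(C\theta\sqrt n)^\ell\sqrt p$, and $\ell-3.1\ge\ell/5$. For $\ell\le2$, $Z$ is a sum of independent centered variables and \eqref{eq:bern} applies.

For $\ell=3$ we split the sum over the three indices. The terms with all indices equal contribute $C_\theta(n+p^{3/2})$. The terms with exactly two equal indices form a linear function of the diagonal entries, given the other entries. The terms with distinct indices sum to $27$ times the average, over a uniformly random partition $[n]=I_1\cup I_2\cup I_3$, of a trace $\Tr(A_{I_1I_2}A'_{I_2I_3}A''_{I_3I_1})$. This is linear in the first block, given the other two.

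In both cases the coefficient vector satisfies $|c|_\infty\lesssim\|Y\|^2$ and $|c|_2\lesssim\sqrt n\|Y\|^2$. So \eqref{eq:bern} gives the bound $C\theta^3n^{3/2}\sqrt p+C_\theta pn$. This suffices, as $p=o(n)$.
\end{proof}

\begin{lemma}\label{lem:frame}
For every invariant homogeneous polynomial $H$ of degree $d\le n^{0.9}$,
\[
\|H(y')\|_2\le C_\theta(C\theta^{1/5})^d\|H\| .
\]
\end{lemma}

\begin{proof}
A tensor of order $d$ over matrices has $2d$ indices. By the first fundamental theorem of invariant theory, the invariant tensors are spanned by tensors $\delta_{\mathfrak p}$ that identify these indices in pairs. For $\beta=2$, each of the $d$ slots is first labeled $Y$ or $Y^\dagger$, and the pairings that occur correspond to permutations.

The Gram matrix of the $\delta_{\mathfrak p}$ has eigenvalues
\begin{equation}\label{eq:gram}
\prod_{(i,j)\in\lambda}(n+j-i)\quad(\beta=2),\qquad\prod_{(i,j)\in\lambda}(n+2j-i-1)\quad(\beta=1),
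\end{equation}
where $\lambda$ runs over the partitions of $d$; see \cite{CS,CM}. They are at least $(n/2)^d$. Projecting $y^{\otimes d}$ onto the invariant tensors, we get
\[
|H(y)|^2\le\frac{\|H\|^2}{d!}\Big(\frac2n\Big)^d\sum_{\mathfrak p}\big|\langle\delta_{\mathfrak p},y^{\otimes d}\rangle\big|^2 .
\]

Each term on the right comes from a product of $s$ traces of words $w_1,\dots,w_s$ of total length $d$. A pairing is determined by such a sequence of words and an ordering of the $d$ slots, and it arises in at least $s!$ ways. Therefore
\[
|H(y)|\le\|H\|\Big(\frac2n\Big)^{d/2}\sum_{(w_1,\dots,w_s)}\frac1{\sqrt{s!}}\prod_{i=1}^s|\Tr w_i(y)| .
\]
There are at most $4^d$ sequences. Apply H\"older's inequality with exponents $2d/|w_i|$, then Lemma \ref{lem:trace} and $d^s/s!\le e^d$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}

For a polynomial $H$ we have $\E_\bg H(y+\sqrt t\,\bg)=e^{t\Delta/2}H(y)$. Inverting this relation, with our choice of $t$, gives
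\[
\E H(y)=\sum_{\ell\ge0}J_\ell(H),\qquad J_\ell(H)=\E\Big[\frac{\mfr(y)^\ell}{(2M)^\ell\ell!}\,(\Delta^\ell H)(y')\Big].
\]
After integrating out $\bg$, the quantity $J_\ell(H)$ is the mean of a polynomial in $y$. It therefore depends only on $b$, and not on $\theta$. Let $H$ be invariant of degree $d$. By \eqref{eq:ynorm} and Lemma \ref{lem:frame},
\begin{equation}\label{eq:J}
|J_\ell(H)|\le C_\theta(C\theta^{1/5})^{d-2\ell}\Big(\frac{C_\theta}{n\sqrt\ell}\Big)^\ell\|\Delta^\ell H\| .
\end{equation}

Define $g_{n,d}$ as the invariant element of the $d$-th chaos such that
\begin{equation}\label{eq:gdef}
\E_\gamma[g_{n,d}h]=\sum_{\ell=0}^KJ_\ell(\hat h_d)\qquad\text{for all invariant }h .
\end{equation}
Since $\|\Delta H\|\le Cn\sqrt d\,\|H\|$, the bound \eqref{eq:J} gives $\|g_{n,d}\|_2\le C_\theta(C\theta^{1/5})^d$. By hypercontractivity, $\|g_{n,d}\|_p\le(p-1)^{d/2}\|g_{n,d}\|_2$. Choosing $\theta$ small in terms of $p$ gives the stated bound.

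It remains to estimate the terms with $\ell>K$ for $h^\sigma$. Let $\mathcal E=x\cdot\nabla$. The Ornstein--Uhlenbeck generator $\Delta-\mathcal E$ acts as $-e$ on the $e$-th chaos. So $\Delta u$ and $(\mathcal E-e)u$ have the same $e$-th chaos component, for any smooth $u$. Using $\mathcal E\Delta=\Delta(\mathcal E-2)$ and induction, we find that $\Delta^\ell u$ has the same $e$-th component as
\[
\prod_{i=0}^{\ell-1}(\mathcal E-e-2i)\,u .
\]
We take $u=h^\sigma$ and $e=d-2\ell$. On $h^\sigma$, the operator $\mathcal E$ acts as $-\partial_s$ on the kernel $\psi_\sigma$. Also $\|\psi_\sigma^{(i)}\|_{L^1}\le C(C\sqrt i/\sigma)^i$. Hence
\[
\big\|\Delta^\ell\widehat{(h^\sigma)}_d\big\|\le C\big(C\sqrt\ell/\sigma+d\big)^\ell\|h\|_\infty .
\]
By \eqref{eq:J}, the $\ell$-th term is at most
\[
C_\theta(C\theta^{1/5})^d\Big(\frac{C_\theta}{n\sigma}+\frac{C_\theta d}n\Big)^\ell\|h\|_\infty .
\]
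Both fractions are $\OO(n^{-\eps/2})$. Summing over $\ell>K$ completes the proof. \qed

\section{Delocalization}\label{sec:del}

Fix a resolvent observable $h$. Let $\mathcal P(x)=\prod_j\partial_{\eta_j^2}\det Q_j$, which is a polynomial in $x$. With $\dif v$ denoting $\pi^{-nk}$ times Lebesgue measure on $(\C^n)^k$,
\begin{equation}\label{eq:boson}
h(x)=\frac{\mathcal P(x)}{\prod_j\det Q_j}=\mathcal P(x)\int e^{-\sum_jv_j^*Q_jv_j}\,\dif v .
\end{equation}
Accordingly, given $x$, let $v_1,\dots,v_k$ be independent circular complex Gaussian vectors with covariances $Q_j^{-1}$.

Let $W\subset\F^n$ be the space of vectors $\sum_jc_jv_j$ if $\beta=2$, or of their real parts if $\beta=1$. Let $\Pi$ be the orthogonal projection onto $W$, and put $\rho_a=|\Pi e_a|$. The exponential in \eqref{eq:boson} depends on $x$ only through $x\Pi$.

\begin{lemma}\label{lem:deloc}
For every $\mathfrak a\in(0,\frac12]$ there is $\mathfrak a'\in(0,\mathfrak a)$ such that, with overwhelming probability,
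\[
\|\Pi_I\Pi\|_{\HS}+\|\Pi_IX\Pi\|_{\HS}\le n^{-\mathfrak a'}\qquad\text{for all }|I|\le n^{1-\mathfrak a}.
\]
\end{lemma}

\begin{proof}
In this proof we divide $z_j$ and $\eta_j$ by $\sqrt n$. Let $\delta=n^{-\mfe}$, with $\mfe$ small in terms of $\mathfrak a$ and $k$. Put
\[
\mathsf p=\prod_j(X-z_j)(X-\bar z_j),\qquad S=\delta^2(|\mathsf p|^2+\delta^2)^{-1}.
\]

\emph{Step 1.} We claim that, with overwhelming probability, $s^*Ss\lesssim\delta^{1/4k}$ for all unit vectors $s$ with at most $n^{1-\mathfrak a}$ nonzero coordinates.

By \eqref{eq:ll}, each of the $2k$ factors of $\mathsf p$ has $\OO(n\delta^{1/4k})$ singular values below $\delta^{1/4k}$. So $\mathsf p$ has $\OO(n\delta^{1/4k})$ singular values below $\delta^{1/2}$, and $\E\langle S\rangle\lesssim\delta^{1/4k}$. The matrix $\E S$ is bounded and commutes with permutations, so its off-diagonal entries are $\OO(1/n)$. Hence $\E s^*Ss\lesssim\delta^{1/4k}$.

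Condition on the overwhelmingly likely event that all $|x_{ab}|\le n^\mfe$. The entries remain i.i.d., and Talagrand's inequality gives $\|\|X\|\|_p\lesssim1$ for $p\le n^{1-2\mfe}$.

Now resample the entry $(a,b)$. We suppress fixed powers of $1+\|X\|$. By the resolvent identity, $s^*Ss$ changes by a bounded number of terms of size $\delta^{-2}n^{\mfe-1/2}|u_a||\tilde w_b|$, or the same with $a$ and $b$ exchanged. Here $u$ is a word in $X,X^*$ applied to $Ss$, and $\tilde w$ is such a vector for the resampled matrix. The latter differs by $\OO(\delta^{-2}n^{\mfe-1/2})$ from the corresponding vector $w$ for $X$. Since $|u|,|w|\lesssim1$, the sum of the squared changes is at most $n^{-1+C\mfe}(1+\|X\|)^C$.

By \eqref{eq:bblm} with $p=n^{1-\mathfrak a/2}$, the variable $s^*Ss$ deviates from its mean by more than $\delta$ with probability at most $e^{-p}$. A union bound over supports and over $\frac14$-nets involves $\exp(Cn^{1-\mathfrak a}\log n)$ vectors. This proves the claim.

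\emph{Step 2.} Fix $X$ such that Step 1 holds, $\|X\|\le3$, and each $X-z_j$ has $\OO(n\delta^2)$ singular values below $\delta^2$. Rescale $v_j$ so that its covariance is
\[
n^{-1}(1+\eta_j^2)(|X-z_j|^2+\eta_j^2)^{-1}\ge c/n .
\]
Write $v_j=v_j'+v_j''$. If $\eta_j\le1$, then $v_j'$ is the component along the singular values below $\delta^2$, and otherwise $v'_j=0$. The two parts are independent, and $v_j''$ has covariance at most $C\delta^{-4}/n$. With overwhelming probability, $|(X-z_j)v_j'|\lesssim\delta$.

Fix a unit vector $c\in\C^k$, and let $w=w'+w''$ be the corresponding element of $W$. With overwhelming probability we have $|w|\gtrsim1$. The coordinates of $w''$ and of $Xw''$, and the component of $w''$ along $w'$, are all $\OO(\delta^{-2}n^{-1/2}\log n)$. It follows that
\[
|w'|\lesssim|w|,\qquad|\mathsf pw'|\lesssim\delta,\qquad|\Pi_Iw''|+|\Pi_IXw''|\le\delta .
\]
For $s$ as in Step 1,
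\[
|s^*w'|^2\le(s^*Ss)\big(|w'|^2+\delta^{-2}|\mathsf pw'|^2\big)\lesssim\delta^{1/4k}|w|^2 .
\]
The same holds for $Xw'$, since $X$ commutes with $\mathsf p$. A net of polynomial size makes these bounds uniform in $c$. As $\dim W\le2k$, the lemma follows.
\end{proof}

We also need to exclude arithmetic structure. Following \cite{TV08}, for $Y\in\F^n$ put
\[
\|Y\|_\mu^2=\sum_a\big(1-|\varphi(Y_a)|^2\big)=2\sum_a\E\sin^2\Big(\tfrac12\Re\big((\chi-\chi')Y_a\big)\Big),
\]
where $\chi'$ is an independent copy of $\chi$. The functional $\|\cdot\|_\mu$ satisfies the triangle inequality, and
\begin{equation}\label{eq:munorm}
c\sum_{a:\,|Y_a|\le c}|Y_a|^2\le\|Y\|_\mu^2\le C|Y|^2 .
\end{equation}
For a standard Gaussian vector $\bg\in\C^k$, let $Y_\bg\in W$ be $2\sum_j\bar\bg_jv_j$, or its real part if $\beta=1$.

Fix $0<\mfc<\min\{\eps/4,\,1/100,\,\mathfrak a'(\frac12)/2\}$ and put $\mfd=\mathfrak a'(\mfc)$. Let $\mathcal V$ be the set of $v$ with the following two properties.
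\begin{itemize}
\item[(V1)] $\max_a\rho_a\le n^{-2\mfc}$, and $\sum_{a\in I}\rho_a^2\le n^{-\mfd}$ whenever $|I|\le n^{1-\mfc}$.
\item[(V2)] $\PP_\bg\big(|Y_\bg|\ge n^{1/2-\mfc},\ \|Y_\bg\|_\mu\le n^\mfc\big)\le\exp(-n^{\mfc/2})$.
\end{itemize}
Let $\varpi$ be a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $x_a$ denoting the $a$-th row of $x$, define
\begin{equation}\label{eq:hdel}
\Xi=\mathbf 1_{\mathcal V}(v)\prod_a\varpi\big(n^{2\mfc-1/2}|x_a\Pi|\big),\qquad
\hd(x)=\mathcal P(x)\int\Xi\,e^{-\sum_jv_j^*Q_jv_j}\,\dif v=h(x)\,\E_v\Xi .
\end{equation}

Under $\gamma$, the law of $(x,v)$ is invariant under $(x,v)\mapsto(VxV^*,Vv)$ for orthogonal or unitary $V$. So the space $E=W+XW$, of dimension at most $4k$, is uniformly distributed given all invariant data. Let $\varrho_a\ge\rho_a$ be the norm of the projection of $e_a$ onto $E$.

For a uniform unit vector $u$, the moments of $n|\Pi_Iu|^2$ are dominated by the Gaussian ones. H\"older's inequality over a basis of $E$ and a union bound over $I$ then give, for some $c_1=c_1(k)>0$,
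\begin{equation}\label{eq:haar}
\E_V\exp\Big(c_1n\max_{|I|=\ell}\sum_{a\in I}\varrho_a^2\Big)\le(Cn/\ell)^\ell .
\end{equation}

\begin{lemma}\label{lem:cut}
For every $D$ we have $\E_\mu(h-\hd)=\OO(n^{-D})$. Moreover, $\|h-\hd\|_{L^2(\gamma)}\le\exp(-n^{0.95})$.
\end{lemma}

\begin{proof}
Since $0\le h\le n^C$, it suffices to bound $\PP(\Xi\ne1)$.

\emph{The measure $\gamma$.} We have $\PP(\|X\|>3)\le e^{-cn}$. On the complement, \eqref{eq:haar} shows that (V1) or a row cutoff fails with probability at most $\exp(-cn^{0.96})$.

For (V2), fix $\bg$ and condition on $R=|Y_\bg|\ge n^{1/2-\mfc}$. Then $Y_\bg$ is uniform on a sphere. The density of its first $\lfloor n/2\rfloor$ coordinates is at most a constant times that of independent Gaussians of variance $R^2/n$. For such a Gaussian $y$ we have $\E(1-|\varphi(y)|^2)\gtrsim n^{-2\mfc}$. Hence
\[
\E\big[e^{-\|Y_\bg\|_\mu^2}\,\big|\,R\big]\le C\exp(-cn^{1-2\mfc}).
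\]
By Markov's inequality, (V2) fails with probability at most $\exp(-cn^{0.98})$.

\emph{The measure $\mu$.} Lemma \ref{lem:deloc} gives (V1) and the row cutoffs. Under Cram\'er's condition, $1-|\varphi(y)|^2\gtrsim\min(|y|^2,1)$. Then (V1) implies $\|Y\|_\mu^2\gtrsim\min(|Y|^2,n^{4\mfc})$ on $W$, and (V2) is automatic.

In the general case we have $\eta_j\ge n^{-1+\eps}$, and we use the randomness of $v$. Put $\Sigma_j=(Q_j+n^{-1+2\mfc})^{-1}$ and $T_j=\Tr\Sigma_j$. By \eqref{eq:ll} we may fix $x$ such that
\[
(\Sigma_j)_{aa}\lesssim T_j/n,\qquad\|\Sigma_j\|\lesssim n^{-\mfc}T_j .
\]
(For $\eta_j\ge\sqrt n$ these bounds are trivial.) We also have $\Sigma_j\le Q_j^{-1}\le2n^{1+2\mfc-2\eps}\Sigma_j$.

Fix $\bg$. Suppose first that $|\bg_j|^2T_j\le n^{3\mfc}$ for all $j$. Then $|Y_\bg|^2\lesssim n^{1+5\mfc-2\eps}=o(n^{1-2\mfc})$, except with probability $\exp(-cn^\mfc)$.

Otherwise, for some $j$, we can write $Y_\bg=Y_0+Z$ with $Y_0$ and $Z$ independent. Here $Z$ is Gaussian with covariance $n^{3\mfc}\Sigma_j/T_j$, or the real part of such a vector. Let $Z'$ be an independent copy of $Z$. Except with probability $\exp(-cn^\mfc)$, the vector $Z-Z'$ has coordinates $o(1)$ and squared norm at least $cn^{3\mfc}$. Then $\|Z-Z'\|_\mu>2n^\mfc$ by \eqref{eq:munorm}, so $Y_0+Z$ and $Y_0+Z'$ cannot both have $\|\cdot\|_\mu\le n^\mfc$. Hence
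\[
\PP\big(\|Y_\bg\|_\mu\le n^\mfc\,\big|\,Y_0\big)^2\le\exp(-cn^\mfc).
\]
Averaging over $\bg$ and applying Markov's inequality gives (V2) with overwhelming probability.
\end{proof}

\section{Comparison with the signed model}

\begin{proposition}\label{prop:comp}
For every $D$, if $K$ is large then $\E_\mu\hd=\E_{\zeta=1}\hd+\OO(n^{-D})$.
\end{proposition}

\begin{proof}
Let $\nu=\mu_1^{\otimes n}-\mu^{\otimes n}$ be the difference of the two laws of a row. For $v\in\mathcal V$ put
\[
\omega_a(x_a)=\varpi\big(n^{2\mfc-1/2}|x_a\Pi|\big)\exp\Big(-\sum_j|x_av_j-z_jv_{j,a}|^2\Big).
\]

\emph{One row.} Let $x_a^\kappa$ be a monomial of degree at most $2k$. We claim that, uniformly in $v\in\mathcal V$,
\begin{equation}\label{eq:row}
\Big|\int x_a^\kappa\,\omega_a\,\dif\nu\Big|\lesssim n^{1-\mfc(K-2k)} .
\end{equation}
Up to a phase, the Gaussian factor in $\omega_a$ is the average over $\bg$ of $e^{\ii\Re(x_aY_\bg)}$. The cutoff is a superposition of functions $e^{\ii\Re(x_aY')}$ with $Y'\in W$. This superposition has bounded total mass, and the mass of $\{|Y'|>1\}$ is superpolynomially small. So it suffices to bound
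\[
\partial^\kappa\Big(\prod_b\tilde\varphi(Y_b)-\prod_b\varphi(Y_b)\Big),\qquad Y=Y_\bg+Y',\quad|Y'|\le1 .
\]
We have $|\varphi|\le1$ and $|\tilde\varphi(y)|\le e^{-c|y|^2}$, and all derivatives of both functions are bounded. By (V1), $|Y_b|\le n^{-2\mfc}|Y|$.

If $|Y|\le n^\mfc$, then $|Y_b|\le n^{-\mfc}$. We exchange the factors one at a time. Since $\varphi$ and $\tilde\varphi$ agree to order $K$, this gives \eqref{eq:row}.

If $|Y|\ge n^\mfc$, the first product contributes $\OO(e^{-c|Y|^2})$ and the second contributes $\OO(e^{-\|Y\|_\mu^2/2})$. Suppose that also $|Y|\le2n^{1/2-\mfc}$. Then at most $n^{1-\mfc}$ coordinates of $Y$ exceed $c$, so (V1) and \eqref{eq:munorm} give $\|Y\|_\mu\gtrsim|Y|$. For larger $|Y|$, (V2) gives $\|Y\|_\mu\ge n^\mfc-C$, except on a set of $\bg$ of probability $\exp(-n^{\mfc/2})$. This proves \eqref{eq:row}.

\emph{All rows.} Expand $(\mu^{\otimes n}+\nu)^{\otimes n}$ according to the set $J$ of rows that carry $\nu$. Fix $J\ne\emptyset$ and condition on the other rows, whose law is a probability measure.

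Let $A_j$ be the matrix formed by the rows of $x-z_j$ in $J$, and put $Q_j^J=Q_j-A_j^*A_j\ge\eta_j^2$. Let $\E_v^J$ denote expectation over Gaussian $v_j$ with covariances $(Q_j^J)^{-1}$. Then
\[
\hd=\frac{\mathcal P(x)}{\prod_j\det Q_j^J}\;\E_v^J\Big[\mathbf 1_{\mathcal V}\prod_{a\notin J}\varpi\big(n^{2\mfc-1/2}|x_a\Pi|\big)\prod_{a\in J}\omega_a(x_a)\Big].
\]
Now $\det Q_j=\det Q_j^J\cdot\det\big(1+A_j(Q_j^J)^{-1}A_j^*\big)$, and the last determinant has size $|J|$. So the prefactor is a polynomial of degree at most $2k$ in each row of $J$. The absolute values of its coefficients sum to at most $n^{C|J|}$.

By \eqref{eq:row}, the term indexed by $J$ is at most $(n^{C-\mfc K})^{|J|}$. Summing over $J\neq\emptyset$ proves the proposition.
\end{proof}

\section{A priori bound for complex parameters}

\begin{proposition}\label{prop:apriori}
For all $\zeta\in\mathcal U$ we have $|\E_\zeta\hd|\le\exp(n^{0.88})$.
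\end{proposition}

\begin{proof}
Put $\eta_*=n^{3/8}$ and $t=2k/\eta_*$.

\emph{Step 1: derivatives of $\mathcal P$.} Up to sign, $\det Q_j$ is the determinant of
\[
\mathcal H=\begin{pmatrix}-\ii\eta_j&x-z_j\\(x-z_j)^*&-\ii\eta_j\end{pmatrix}.
\]
The derivative of $\det\mathcal H$ in $m$ rank-one directions $u_iw_i^*$ of norm one is $\det\mathcal H\cdot\det[w_i^*\mathcal H^{-1}u_{i'}]_{i,i'}$. Its modulus is at most the product of the $2n-m$ largest singular values of $\mathcal H$. This product is at most $\eta_*^{-m}\det(Q_j+\eta_*^2)$.

A rank-one change of $x$ is a sum of two such directions, and $\partial_{\eta_j}$ is a sum of $2n$ of them. So every $m$-th derivative of $\mathcal P$ in rank-one directions of norm at most one is bounded by
\begin{equation}\label{eq:Psharp}
t^m\mathcal P^\sharp,\qquad\text{where}\quad\mathcal P^\sharp=n^C\prod_j\det(Q_j+\eta_*^2).
\end{equation}

\emph{Step 2: conditioning on $x\Pi$.} Fix $v$. Write $x=x^\parallel+x^\perp$ with $x^\parallel=x\Pi$. In \eqref{eq:hdel}, only $\mathcal P$ depends on $x^\perp$. Insert the density \eqref{eq:L} and integrate by parts in $x^\perp$. This gives
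\[
\E_\gamma\Big[\mathcal P\sum_d\zeta^dL_d\,\Big|\,x^\parallel\Big]
=\E\Big[\prod_\alpha b\big(\zeta(x^\parallel_\alpha+\ii Y_\alpha+\partial^\perp_\alpha)\big)\mathcal P\,\Big|\,x^\parallel\Big].
\]
Here $Y$ is an independent copy of $x^\parallel$. For $\alpha=(a,b)$, each component of $\partial_\alpha^\perp$ is a derivative in a direction proportional to $e_ae_b^*(1-\Pi)$, of norm at most one.

For a polynomial $q=\sum_\kappa q_\kappa s^\kappa$, put $\|q\|_t=\sum_\kappa|q_\kappa|t^{|\kappa|}$. By \eqref{eq:Psharp}, the last integrand is at most $\mathcal P^\sharp\prod_\alpha\|b(\zeta(x_\alpha^\parallel+\ii Y_\alpha+\cdot))\|_t$.

\emph{Step 3: one entry.} Let $\Theta(u)=\min(|u|^3,|u|^2)$ and $f(y)=\min(C|y|^3,0.49|y|^2)$. For $u,y\in\R^\beta$ we claim that
\begin{equation}\label{eq:site}
\log\|b(\zeta(u+\ii y+\cdot))\|_t\le Ct^3+C\Theta(u)+f(y).
\end{equation}
Fix small constants $\delta'\ll\delta$. If $|u|,|y|\le\delta$, the claim follows from $b=1+\OO(|y|^3)$. If $|y|\ge\delta$ and $|u|\le\delta'$, then by \eqref{eq:bbound} the norm is at most
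\[
e^{0.45|y|^2}+C\delta'(1+|y|)^{\deg b}\le e^{0.49|y|^2}.
\]
If $|u|\ge\delta'$, the claim follows from the polynomial growth of $b$.

The rows $Y_a$ of $Y$ are independent standard Gaussian vectors of bounded dimension, and $|Y_{ab}|\le|Y_a|\rho_b$. Therefore
\[
\E\exp\Big(\sum_bf(Y_{ab})\Big)\le\E\exp\Big(\min\Big\{C|Y_a|^3\sum_b\rho_b^3,\ 0.49|Y_a|^2\Big\}\Big)\le1+C\sum_b\rho_b^3 .
\]
We multiply these bounds, integrate over $v$, and use $n^2t^3\lesssim n^{7/8}$. The result is
\begin{equation}\label{eq:mid}
|\E_\zeta\hd|\le e^{Cn^{7/8}}\,\E_\gamma\Big[\prod_j\frac{\det(Q_j+\eta_*^2)}{\det Q_j}\;\E_v\,\Xi e^{C\Lambda}\Big],
\end{equation}
where
\[
\Lambda=n\sum_b\rho_b^3+\sum_\alpha\Theta(x_\alpha^\parallel).
\]

\emph{Step 4: averaging over conjugations.} The determinants in \eqref{eq:mid} are invariant, so we may average $\Xi e^{C\Lambda}$ over $(VxV^*,Vv)$ with $V$ Haar distributed.

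We first show that
\begin{equation}\label{eq:crude}
\Lambda\le o(n)(1+\|X\|^2)\qquad\text{when }\Xi\ne0 .
\end{equation}
Recall that $|x^\parallel_{ab}|\le|x_a\Pi|\rho_b$. In the columns with $\rho_b^2\le2kn^{-1+\mfc}$, the row cutoffs give $|x_{ab}^\parallel|\le n^{-\mfc}$. There are at most $n^{1-\mfc}$ other columns, and by (V1) they carry at most a fraction $n^{-\mfd}$ of $\|x^\parallel\|_{\HS}^2$. Since $\|x^\parallel\|_{\HS}^2\le2kn\|X\|^2$ and $\max_b\rho_b=o(1)$, we get \eqref{eq:crude}.

Now let $\|X\|\le3$, so that $|x_{ab}^\parallel|\le3\sqrt n\varrho_a\varrho_b$. For a small constant $\eps_0$, let $U$ be the event
\[
\max_b\varrho_b\le\eps_0,\qquad\max_b\sum_a\varrho_a^2\min(1,\sqrt n\varrho_a\varrho_b)\le\eps_0 .
\]
We claim that $\PP_V(U^c)\le e^{-cn}$. At most $4kn/A^2$ indices have $\varrho_a>A/\sqrt n$. For a large constant $A$, \eqref{eq:haar} shows that these indices contribute at most $\eps_0/2$ to $\sum_a\varrho_a^2$, except with probability $e^{-cn}$. It also shows that $\max_b\varrho_b\le\eps_0/(8kA)$, except with probability $e^{-cn}$. These two bounds imply $U$. By \eqref{eq:crude}, the event $U^c$ contributes at most $1$ to the average.

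On $U$, let $I=\{a:\varrho_a>n^{-3/8}\}$, so that $|I|\le4kn^{3/4}$. Separating the pairs $(a,b)$ with both indices outside $I$, we find
\[
\Lambda\le Cn^{3/4}+C\eps_0n\sum_{a\in I}\varrho_a^2 .
\]
For $\eps_0$ small, \eqref{eq:haar} therefore bounds the average of $\Xi e^{C\Lambda}$ by $\exp(Cn^{3/4}\log n)$.

For $\|X\|>3$ we use \eqref{eq:crude} and the Gaussian tail of $\|X\|$. The contribution of this event is $\OO(1)$ in $L^2(\gamma)$.

\emph{Step 5: the determinants.} Let $\mathcal N_j=\eta_*^2\Tr(|x-z_j|^2+\eta_*^2)^{-1}$. Since $\eta_j\ge n^{-C_0}$, the $j$-th ratio in \eqref{eq:mid} is at most $\exp(C\mathcal N_j\log n)$. By \eqref{eq:ll}, $\E_\gamma\mathcal N_j\lesssim\eta_*\sqrt n=n^{7/8}$. Also $\mathcal N_j$ is Lipschitz in $x$ with constant $C\sqrt n/\eta_*$.

By Gaussian concentration, the product of the ratios has $L^2$ norm at most $\exp(Cn^{7/8}\log n)$. Inserting this and Step 4 in \eqref{eq:mid} completes the proof.
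\end{proof}

\section{Proof of Proposition \ref{prop:key}}

For $|s|\le n^{-1/4}$, the function $h_s(x)=h(e^sx)$ is a bounded multiple of a resolvent observable, after a slight change of $r$, $\eps$ and $C_0$. Consider the polynomial
\[
\mathcal F(\zeta)=\int_{|s|\le n^{-1/4}}\psi_\sigma(s)\,\E_\zeta(h_s)_{\rm del}\,\dif s=\sum_d\mathcal F_d\zeta^d .
\]
The omitted values of $s$ have $|\psi_\sigma|$-mass at most $e^{-n}$. By Lemma \ref{lem:cut} and Proposition \ref{prop:comp},
\[
\mathcal F(1)=\E_\mu h^\sigma+\OO(n^{-D}).
\]

Let $d_*=\lfloor n^{0.9}\rfloor$. For $d\le d_*$, Lemma \ref{lem:cut} and the bound $\|L_d\|_2\le n^{3d}$ give
\[
\mathcal F_d=\E_\gamma[L_dh^\sigma]+\OO\big(\exp(-n^{0.94})\big).
\]
In particular $|\mathcal F_d|\le n^C3^{-d}$, by Proposition \ref{prop:low}.

The remainder $\mathcal R(\zeta)=\sum_{d>d_*}\mathcal F_d\zeta^d$ is therefore $\OO(\exp(n^{0.88}))$ on $\mathcal U\subset\D_2$, by Proposition \ref{prop:apriori}. It vanishes to order more than $d_*$ at the origin. Let $\phi:\mathcal U\to\D_1$ be a conformal map with $\phi(0)=0$, which does not depend on $n$. The Schwarz lemma gives
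\[
|\mathcal R(1)|\le|\phi(1)|^{d_*}\sup_{\mathcal U}|\mathcal R|\le\exp(-cn^{0.9}).
\]

By Proposition \ref{prop:low}, we conclude that
\[
\E_\mu h^\sigma=\sum_{d\le d_*}\E_\gamma[g_{n,d}h^\sigma]+\OO\big(n^{-D}+n^{C-\eps K/4}\big).
\]
The terms with $d>(\log n)^2$ are superpolynomially small. So for $K$ large the proposition holds with
\begin{equation}\label{eq:gn}
g_n=\sum_{d\le(\log n)^2}g_{n,d}.
\end{equation}
\qed

\section{Asymptotic expansion in the complex case}

In this section $\beta=2$ and $\Phi=\Phi_{f,z}$. Under $\gamma$, the eigenvalues of $x$ form a determinantal process. Its kernel $\mathsf K$ is the projection in $L^2(\C)$ onto the span of $\lambda^je^{-|\lambda|^2/2}$ for $j<n$. Let $\mathsf K_\infty$ be the projection obtained by allowing all $j$. Since $\mathsf K(\lambda,\lambda)\le1/\pi$, all moments of $\Phi$ are bounded.

\begin{proposition}\label{prop:gin}
For every $J$, the quantity $\E_\gamma[g_n\Phi]$ has an expansion of the form \eqref{eq:exp}. Its first coefficients are $c_0=I_f(1)$, $c_1=0$ and $c_2=a(z)I_f'(1)$, where $a(z)$ does not depend on $f$ or $k$.
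\end{proposition}

\subsection{Existence of the expansion}

\begin{lemma}\label{lem:rat}
For $n\ge d^{10}$ we have
\[
\E_\gamma[g_{n,d}\Phi]=\frac{N_d(n^{-1/2})}{\prod_{|i|<d}(1+i/n)^d}+\OO(e^{-cn}).
\]
Here $N_d$ is a Laurent polynomial of degree $\OO(d^2)$ whose coefficients do not depend on $n$.
\end{lemma}

\begin{proof}
Call a product of traces of words a \emph{multitrace}. The operator $\Delta$, and multiplication by $\mfr$, map multitraces to combinations of multitraces with coefficients polynomial in $n$. The mean of a multitrace at the random point $y$ of Section \ref{sec:low} is also a polynomial in $n$.

So the functional in \eqref{eq:gdef} maps multitraces to Laurent polynomials in $n$. To obtain $g_{n,d}$ from it, one inverts the Gram matrix \eqref{eq:gram} and applies $e^{-\Delta/2}$. Hence $g_{n,d}$ is a combination of multitraces in $x,x^*$ of degree at most $d$. The coefficients are Laurent polynomials in $n$ of degree $\OO(d^2)$, divided by $\prod_{|i|<d}(n+i)^d$.

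Next use the Schur decomposition $x=U(\mathsf D+T)U^*$. Here $\mathsf D$ is the diagonal matrix of eigenvalues, and $T$ is strictly upper triangular with independent Gaussian entries, independent of $\mathsf D$. The mean over $T$ of a multitrace is a symmetric polynomial in $(\lambda_i,\bar\lambda_i)$ of degree at most $d$. By Wick's rule, each of its coefficients counts index assignments subject to equalities and strict inequalities. So each is a polynomial in $n$.

It remains to compute the mean of $\Phi$ times a symmetrized monomial. Expand the correlation functions into cycles. In the basis above, $\mathsf K\lambda^a\bar\lambda^b\mathsf K$ is a weighted shift with entries $(j+a)!/\sqrt{j!(j+a-b)!}$.

A cycle that contains none of the $k$ arguments of $f$ is a trace of a product of such shifts. It is a sum over $j$ of a polynomial in $j$, hence a polynomial in $n$.

The other cycles consist of chains $(\mathsf Kq_1\mathsf K\cdots q_s\mathsf K)(w,w')$ between arguments of $f$, where the $q_i$ are monomials. Replacing $\mathsf K$ by $\mathsf K_\infty$ affects only basis functions of index at least $n-d$. These are exponentially small in the bulk, so the error is $\OO(e^{-cn})$.

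On entire functions, $\mathsf K_\infty\lambda^a\bar\lambda^b\mathsf K_\infty$ acts as $\partial^b\lambda^a$. So the chain equals $\mathsf K_\infty(w,w')$ times a polynomial in $(w,\bar w')$. After translating all arguments by $\sqrt nz$, the phases cancel around each cycle, and we obtain a polynomial in $\sqrt n$. The number and size of all the terms are at most $n^{Cd^2}$, so the total error is still $\OO(e^{-cn})$.
\end{proof}

By Proposition \ref{prop:low}, $|N_d(n^{-1/2})|\lesssim3^{-d}$ for all $n\ge n_1=\max(n_0,d^{10})$. In particular, $N_d$ has no negative powers.

The points $n^{-1/2}$ with $n\ge n_1$ have gaps at most $n_1^{-3/2}$ in the interval $[0,n_1^{-1/2}]$. Also $(\deg N_d)^2/n_1$ is small if $n_0$ is large. Markov's inequality for polynomials therefore extends the bound to the whole interval. It also bounds the $i$-th derivative there by $C_id^{Ci}3^{-d}$.

So $\E_\gamma[g_{n,d}\Phi]$ has an expansion to order $J$, with coefficients and remainder constant at most $C_Jd^{CJ}3^{-d}$. Summing over $d$ in \eqref{eq:gn} gives the expansion of $\E_\gamma[g_n\Phi]$. Its first three coefficients can be computed for each fixed $d$ separately.

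\subsection{The first correction}

Fix $d$. Let $q_1,\dots,q_s$ be a basis of the real polynomials on $\C$ of degree at most $d$, modulo constants. Let $S_i$ be the centered version of $\sum_jq_i(\lambda_j/\sqrt n)$.

The conditional mean of $g_{n,d}$ given the eigenvalues is a symmetric polynomial of degree at most $d$. So it has the form $\mathsf Q(S_1,\dots,S_s)$ with $\deg\mathsf Q\le d$. By Rider and Vir\'ag \cite{RV}, the vector $S$ converges with all moments to a nondegenerate Gaussian vector. Since $\|\mathsf Q(S)\|_2\lesssim1$, the coefficients of $\mathsf Q$ are bounded.

Work with formal power series in $\vartheta\in\R^s$, and put $q=\sum_i\vartheta_iq_i$. We have
\[
\E_\gamma[\Phi e^{\vartheta\cdot S}]=\E^\vartheta[\Phi]\;\E_\gamma e^{\vartheta\cdot S}.
\]
Here $\E^\vartheta$ refers to the determinantal process that projects onto $e^{q(\cdot/\sqrt n)/2}\operatorname{Ran}\mathsf K$. Each Taylor coefficient of its kernel is a finite combination of chains. As above, we may replace $\mathsf K$ by $\mathsf K_\infty$ and translate by $\sqrt nz$. The exponent then becomes
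\[
q\Big(z+\frac w{\sqrt n}\Big)=u(w)+\overline{u(w)}+\frac{\Delta q(z)}{4n}|w|^2+\OO(n^{-3/2}).
\]
Here $u$ is a holomorphic polynomial, and the error is a polynomial in $w$ with coefficients $\OO(n^{-3/2})$.

Multiplication by $e^u$ formally preserves $\operatorname{Ran}\mathsf K_\infty$. So the term $u+\bar u$ only conjugates the kernel by a phase, and it can be dropped. The term in $|w|^2$ changes the density parameter to $\tau=1-\Delta q(z)/4n$. Coefficient by coefficient in $\vartheta$, we obtain
\[
\E^\vartheta[\Phi]=I_f(1)-\frac{\Delta q(z)}{4n}I_f'(1)+\OO(n^{-3/2}).
\]
Applying $\mathsf Q(\partial_\vartheta)$ at $\vartheta=0$ gives
\[
\E_\gamma[g_{n,d}\Phi]=I_f(1)\,\E_\gamma g_{n,d}-\frac{I_f'(1)}{4n}\sum_i\Delta q_i(z)\,\E_\gamma\partial_i\mathsf Q(S)+\OO(n^{-3/2}).
\]
The sum over $i$ does not depend on $f$ or $k$, and $\E_\gamma g_{n,d}=\mathbf 1_{d=0}$. This proves Proposition \ref{prop:gin}. \qed

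\subsection{Proof of Theorem \ref{thm:exp}}

We return to the units of Section \ref{sec:main}.

\emph{Part (ii).} The expansion follows from Theorem \ref{thm:main} and Proposition \ref{prop:gin}. The coefficients are determined by the left side of \eqref{eq:exp}, so they do not depend on the choice of $g_n$.

To identify $a(z)$, take $k=1$, so that $I_f(\tau)=\frac\tau\pi\int f$. The function $a$ is continuous, because the expansion is uniform in $z$. Choose $f$ with integral one and vanishing moments of orders one to three. For $\phi\in C_c^\infty(\D_1)$ we then have $n\int\phi(z)\Phi_{f,z}\,\dif^2z=\sum_i\phi(\lambda_i)+\OO(1/n)$. Hence
\[
\E\sum_i\phi(\lambda_i)=\frac n\pi\int\phi+\frac1\pi\int\phi\,a+\OO(n^{-1/2}).
\]
By \cite[Corollary 2.4]{CES23}, the left side equals
\[
\frac n\pi\int\phi-\frac{\kappa_4}\pi\int\phi(z)(2|z|^2-1)\,\dif^2z+o(1).
\]
Therefore $a(z)=-\kappa_4(2|z|^2-1)$.

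\emph{Part (i).} By Proposition \ref{prop:gin}, it suffices to prove \eqref{eq:main} for $\Phi_{f,z}$ with error $\OO(n^{-1+C\eps})$. By a Fourier expansion of $f$ and inclusion--exclusion, we may instead consider a product of at most $k$ linear statistics
\[
Z=\frac1{2\pi}\int\Delta_w\big[f_0(\sqrt n(w-z))\big]P_X(w)\,\dif^2w,\qquad f_0\in C_c^\infty(\C).
\]
All constants below depend on finitely many derivatives of $f_0$.

Let $Z^\eta$ be the same integral with $P_X(w,\eta)$ in place of $P_X(w)$, where $\eta=n^{-3/2+\eps}$. Theorem \ref{thm:main} applies to products of the $Z^\eta$. It also applies to
\[
\mathcal S=n\int f_1(\sqrt n(w-z))\big[P_X(w,2\eta)-P_X(w,\eta)\big]\,\dif^2w,
\]
where $f_1\ge0$ is a smooth cutoff equal to one on the support of $f_0$.

The bracket is comparable to $\eta^2\Tr(|X-w|^2+\eta^2)^{-1}$. When $\sigma_{\min}(X-w)\ge n^{-B}$, the difference $P_X(w,\eta)-P_X(w)$ is at most $C\log n$ times this quantity. By \eqref{eq:tv}, it follows that $|Z-Z^\eta|\lesssim\mathcal S\log n$, up to an error that is negligible in any fixed $L^p$.

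By \eqref{eq:ll} at scale $1/n$ and monotonicity in $\eta$, we have $\|\mathcal S\|_p\lesssim n^\xi$ for all $p$. For the Ginibre ensemble,
\[
\PP\big(\sigma_{\min}(G-w)\le s/n\big)\lesssim s^2(1+|\log s|)
\]
by \cite[Eq.\ (4a)]{CES20}. Hence $\E\mathcal S(G)\lesssim n^\xi(n\eta)^2=n^{-1+2\eps+\xi}$.

Theorem \ref{thm:main} and H\"older's inequality, with exponent close to one on $\mathcal S$, now give
\[
\E\mathcal S(X)+\E\big[|g_n|\mathcal S(G)\big]\lesssim n^{-1+3\eps}.
\]
Similarly, all moments of $Z^\eta$ are $\OO(n^\xi)$. This holds for $G$ because $Z(G)$ has bounded moments, and for $X$ by Theorem \ref{thm:main}.

So replacing each $Z$ by $Z^\eta$ changes either side of \eqref{eq:main} by $\OO(n^{-1+4\eps})$. As $\eps$ is arbitrary, this proves (i). \qed

\end{document}
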